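\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{coro}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Pb}{Pb}
\DeclareMathOperator{\HD}{HD}

\begin{document}

\title[Large derivatives and backward contraction]{On large derivatives and backward contraction for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the large derivatives condition and the backward contraction property are equivalent for every rational map of degree at least $2$, with no assumption on renormalization, on periodic points or on growth rates. We determine the asymptotic ratio of the constants in the two conditions: it is $2\ell\,3^{\ell-1}$ at a critical point of order $\ell$. We also show that backward contraction excludes Cremer points, which answers a question of Rivera-Letelier.
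\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Weak hyperbolicity of a one-dimensional map can be expressed by a lower bound for derivatives along critical orbits, or by an upper bound for the size of pull-backs of critical neighborhoods. Bounds of the first kind are natural hypotheses. Bounds of the second kind, introduced by Rivera-Letelier \cite{R}, are the ones used in the study of invariant measures and of the geometry of Julia sets \cite{BRSS,R,RS}. The purpose of this paper is to show that for rational maps they carry the same information.

Let $f$ be a rational map of degree at least $2$, with Julia set $J(f)$, critical set $\Crit(f)$ and set of critical values $CV(f)$. Put $\Crit'(f)=\Crit(f)\cap J(f)$; we assume that this set is not empty. Let $\ell_c$ be the local degree of $f$ at $c$, and let $\ell_{\max}(f)$ be its maximum over $\Crit'(f)$. Distances and norms of derivatives refer to an arbitrary fixed smooth conformal metric on $\CC$. One may take the spherical metric or, for a polynomial, a metric which is Euclidean on a large disk. The component of $f^{-1}(B(f(c),\delta))$ containing $c$ is denoted by $\tB(c,\delta)$.

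\begin{definition}\label{def:bc}
Let $r>1$. The map $f$ is \emph{backward contracting with constant $r$}, written $f\in BC(r)$, if for all sufficiently small $\delta>0$, all $c\in\Crit'(f)$, all $n\ge0$ and all components $W$ of $f^{-n}(\tB(c,r\delta))$,
$$\dist(W,CV(f))\le\delta\quad\Longrightarrow\quad\diam(W)<\delta .$$
We write $f\in BC(\infty)$ if this holds for every $r>1$.
\end{definition}

\begin{definition}\label{def:ld}
Let $K>0$. The map $f$ has \emph{large derivatives with constant $K$}, written $f\in LD(K)$, if $\Crit'(f)$ has a neighborhood $V$ such that $|Df^n(f(c))|\ge K$ whenever $c\in\Crit'(f)$, $n\ge1$ and $f^n(c)\in V$. We write $f\in LD(\infty)$ if this holds for every $K>0$.
\end{definition}

For example, $f\in LD(\infty)$ if $|Df^n(v)|\to\infty$ for each critical value $v\in J(f)$. We allow $n=0$ in Definition~\ref{def:bc}, as in \cite{RS}; this only forbids a point of $\Crit'(f)$ to be a critical value. Both conditions exclude critical relations in $J(f)$. In \cite{R} such relations are admitted by treating a block of critical points as a single one, and we do not pursue that variant.

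For interval maps, $LD(\infty)$ implies $BC(\infty)$ by a theorem of Bruin, Rivera-Letelier, Shen and van Strien \cite{BRSS}, whose proof relies on the one-sided Koebe principle. For complex maps the implication has been known in two cases. Rivera-Letelier \cite[Theorem A]{R} proved $BC(\infty)$ for rational maps with $\sum_n|Df^n(v)|^{-1}<\infty$ at the critical values in $J(f)$, by Przytycki's method of shrinking neighborhoods \cite{P}. Li and Shen \cite[Theorem A]{LS} proved that $LD(K_0r)$ implies $BC(r)$ for polynomials which are at most finitely renormalizable and have only hyperbolic periodic points. Their constant $K_0$ depends on the degree, and their proof uses puzzles and the complex bounds of \cite{KS}. These are still the two classes quoted in recent work; see \cite[Fact 1.3]{J}.

We shall remove all of these restrictions and find the best constant. For $c'\in\Crit'(f)$, let $K(f,c')\in[0,\infty]$ be the supremum of the numbers $K\ge0$ for which the inequality in Definition~\ref{def:ld} holds with $V$ some neighborhood of the single point $c'$. Put
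$$\kappa(\ell)=2\ell\,3^{\ell-1},\qquad \Lambda(f)=\min_{c\in\Crit'(f)}\frac{K(f,c)}{\kappa(\ell_c)} .$$
The following is proved in \S\ref{sec:ld2bc}.

\begin{theoalph}[Large derivatives imply backward contraction]\label{thm:A}
For each integer $\ell\ge2$ there is $C=C(\ell)>0$ with the following property. If $f$ is a rational map with $\ell_{\max}(f)\le\ell$, and $r>1$ satisfies
$$\Lambda(f)>r+Cr^{\frac{\ell-2}{\ell-1}},$$
then $f\in BC(r)$. In particular, with $K_0=(C+2)\kappa(\ell)$, the condition $LD(K_0r)$ implies $BC(r)$ for every $r>1$.
\end{theoalph}

A converse for polynomials, with an unspecified constant, is \cite[Theorem B]{LS}. In \S\ref{sec:bc2ld} we prove a converse which matches Theorem~\ref{thm:A}.

\begin{theoalph}[Backward contraction implies large derivatives]\label{thm:B}
For each integer $\ell\ge2$ there is $C=C(\ell)>0$ such that every rational map $f\in BC(r)$ with $\ell_{\max}(f)\le\ell$ satisfies
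$$\Lambda(f)\ge r-Cr^{\frac{\ell-2}{\ell-1}} .$$
\end{theoalph}

\begin{coro}\label{cor:equiv}
A rational map satisfies $BC(\infty)$ if and only if it satisfies $LD(\infty)$.
\end{coro}

More precisely, the supremum of the backward contraction constants of $f$ is asymptotic to $\Lambda(f)$ when the latter is large. If the critical points in $J(f)$ are simple, it equals $\frac1{12}\min_cK(f,c)$ up to a bounded additive error. In Appendix~\ref{sec:sharp} we construct polynomials for which $\Lambda(f)$ is finite and arbitrarily large, and deduce that the factor $\kappa(\ell)$ is optimal. We make no such claim for the error term.

\begin{coro}\label{cor:sharp}
Let $\ell\ge2$. If $\kappa'>\kappa(\ell)$, then for all large $r$, $LD(\kappa'r)$ implies $BC(r)$ for all rational maps with $\ell_{\max}\le\ell$. If $0<\kappa'<\kappa(\ell)$, this implication fails for arbitrarily large $r$, already for polynomials with the Euclidean metric.
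\end{coro}

Applications of backward contraction usually require expansion away from critical points as a second hypothesis. Using his connecting lemma, Rivera-Letelier showed that $BC(r)$, with $r$ large depending on $f$, excludes Siegel disks and Herman rings, and that it excludes Cremer points when $J(f)\ne\CC$. He asked for a more direct proof, and whether a map in $BC(\infty)$ can have a Cremer point \cite[\S\S1.4--1.5]{R}. The next theorem, proved in \S\ref{sec:shrink}, settles both points.

\begin{theoalph}[Backward contraction implies shrinking]\label{thm:C}
There is an absolute constant $r_*$ such that the following hold for every rational map $f\in BC(r_*)$.
\begin{enumerate}
\item Each $x\in J(f)$ which is not a parabolic periodic point has a neighborhood $\Omega$ such that the maximal diameter of a component of $f^{-n}(\Omega)$ tends to $0$ as $n\to\infty$.
\item The map $f$ is uniformly expanding on each forward invariant compact subset of $J(f)$ which contains no critical point and no parabolic periodic point.
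\item The map $f$ has no Cremer point, Siegel disk or Herman ring.
\end{enumerate}
\end{theoalph}

Theorems~\ref{thm:A} and \ref{thm:C} extend \cite[Theorem II]{RS}, which concerns the two classes mentioned above, to all rational maps with large derivatives and no parabolic cycle.

\begin{coro}\label{cor:stat}
Let $f\in LD(\infty)$ be a rational map without parabolic cycles. Then $f$ has a unique conformal probability measure $\mu$ of exponent $\HD(J(f))$ on $J(f)$, and a unique invariant probability measure absolutely continuous with respect to $\mu$. The latter is super-polynomially mixing. The hyperbolic dimension of $f$ equals $\HD(J(f))$, and $J(f)$ is locally connected if it is connected.
\end{coro}

Indeed, Rivera-Letelier and Shen \cite[Main Theorem and \S2.2]{RS} prove these conclusions for each rational map in $BC(\infty)$ which has no neutral periodic point and is uniformly expanding on the set of points of $J(f)$ whose orbits avoid any given neighborhood of $\Crit'(f)$. These hypotheses hold by Theorems~\ref{thm:A} and \ref{thm:C}.

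The difficulty in Theorem~\ref{thm:A} is that no Koebe space is available to start with. We get around this by estimating, in one induction on time, the pull-backs of all disks centered at postcritical points near $\Crit'(f)$. If a disk fails to pull back univalently, the obstruction is another postcritical point, possibly very close to its boundary. The induction hypothesis applies to a disk centered at that point. The two disks overlap in a lens of definite size, and the Koebe theorem carries the estimate from the lens to the middle of the original disk. An induction over a family of disks which keep away from the boundary of a fixed neighborhood goes back to Ma\~n\'e's admissible squares \cite{M}.

\medskip
\noindent{\bf Terminology and notation.}
We write $\D(z,s)$ for a Euclidean disk, $\D(s)=\D(0,s)$ and $\D=\D(1)$. A \emph{pull-back} of an open set $\Omega$ by $f^n$, $n\ge0$, is a component of $f^{-n}(\Omega)$. A \emph{chain} is a sequence $U_0,\dots,U_n$ in which each $U_j$, $j<n$, is a component of $f^{-1}(U_{j+1})$. If $U_n$ is a topological disk and $U_j,\dots,U_{n-1}$ contain no critical point, then $f^{n-j}:U_j\to U_n$ is conformal. If $c$ is a critical point, $n\ge1$ and $f^n(c)\in\Omega$, then $\Pb_{c,n}(\Omega)$ is the pull-back of $\Omega$ by $f^{n-1}$ which contains $f(c)$. For standard facts on rational maps we refer to \cite{Mi}.

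\section{Large derivatives imply backward contraction}\label{sec:ld2bc}

From now on $f$ is a rational map with $\ell_{\max}(f)\le\ell$. In \S\ref{sec:ld2bc} and \S\ref{sec:bc2ld}, constants implied by $O(\cdot)$ depend only on $\ell$. When a critical point is called $c'$, we abbreviate $\ell_{c'}$ to $\ell'$.

\subsection{Preparation}\label{ss:prep}
Fix a repelling periodic orbit $E$ with at least three points and containing no critical value. Choose the coordinate on $\CC$ so that $\infty\in E$, and write the metric on $\C$ as $\sigma(z)|dz|$. Call an open set \emph{free} if it is disjoint from $E$ and from the forward orbits of the critical points in the Fatou set. Pull-backs of a free set are free. In particular they lie in $\C$, and all critical points and critical values in them belong to $J(f)$.

By Sullivan's theorem and the classification of Fatou components, the closure of the forward orbit of a compact subset of the Fatou set meets $J(f)$ only in parabolic periodic points. Hence each point of $J(f)\setminus E$ which is not a parabolic periodic point has a free neighborhood. Also, the pull-backs of a small neighborhood of $\Crit'(f)$ stay at a definite distance from the critical values in the Fatou set.

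For $v\in f(\Crit'(f))$, put
$$\psi_v(z)=\sigma(v)(z-v),\qquad B_v(t)=\{|\psi_v|<t\}.$$
For $c\in\Crit'(f)$, choose a local coordinate $\phi_c$ at $c$ with $\psi_{f(c)}\circ f=\phi_c^{\ell_c}$, and let $D_c(t)$ be the component of $f^{-1}(B_{f(c)}(t))$ containing $c$. Fix $t_*>0$ so small that the disks $B_v(t_*)$ are pairwise disjoint, the sets $D_c(t_*)$ are free and pairwise disjoint, and $\phi_c$ maps $D_c(t)$ conformally onto $\D(t^{1/\ell_c})$ for $t\le t_*$. As $z,z'\to v$, the ratio of $\dist(z,z')$ to $|\psi_v(z)-\psi_v(z')|$ tends to $1$. Thus for any $\eta\in(0,1)$ and all small $t$,
$$D_c((1-\eta)t)\subset\tB(c,t)\subset D_c((1+\eta)t).$$

A \emph{return} to $D_{c'}(t)$, $t\le t_*$, is a pair $(c,n)$ with $c\in\Crit'(f)$, $n\ge1$ and $f^n(c)\in D_{c'}(t)$. A statement holds for \emph{all sufficiently deep} returns if there is $t>0$ such that it holds for all returns to the sets $D_{c'}(t)$. For a return to $D_{c'}(t)$, put
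$$\lambda(c,n)=\big|(\psi_{f(c')}\circ f^n\circ\psi_{f(c)}^{-1})'(0)\big|
=|Df^n(f(c))|\,\frac{\sigma(f(c'))}{\sigma(f^{n+1}(c))}.$$
The last factor tends to $1$ as $t\to0$, so $K(f,c')$ can be computed with $\lambda(c,n)$ in place of $|Df^n(f(c))|$. If $G$ is a local inverse of $f^{n-1}$ sending $f^n(c)$ to $f(c)$, then
\begin{equation}\label{eq:lambda}
\lambda(c,n)=\frac{\ell'|\zeta|^{\ell'-1}}{|g'(\zeta)|},\qquad\text{where } g=\psi_{f(c)}\circ G\circ\phi_{c'}^{-1},\quad\zeta=\phi_{c'}(f^n(c)).
\end{equation}

We shall use the following form of the Koebe distortion theorem. If $g$ is univalent on $\D(MR)$ with $M\ge10$, then for $\zeta_1,\zeta_2\in\D(5R)$,
\begin{equation}\label{eq:koebe}
\begin{aligned}
g'(\zeta_1)&=g'(0)(1+O(1/M)),\\
g(\zeta_1)-g(\zeta_2)&=g'(0)(\zeta_1-\zeta_2)(1+O(1/M)).
\end{aligned}
\end{equation}

The next lemma is the geometric step in the proofs of Theorems~\ref{thm:A} and \ref{thm:C}. Given a free topological disk with a conformal map $\chi$ onto a round disk, write $\Delta(w,s)=\chi^{-1}(\D(\chi(w),s))$ whenever $\D(\chi(w),s)$ lies in the image of $\chi$.

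\begin{lemma}\label{lem:lens}
There is an absolute constant $C_0\ge2$ with the following property. Suppose that $\Delta(w,4s)$ is defined. Let $U_0,\dots,U_m=\Delta(w,2s)$, $m\ge1$, be a chain such that $U_0$ contains a critical point $c$ and $U_1,\dots,U_{m-1}$ contain none. Let $0<b\le t_*/C_0$, and assume that
$$\Pb_{c_1,m}\big(\Delta(f^m(c_1),s/2)\big)\subset B_{f(c_1)}(b)$$
for every $c_1\in\Crit'(f)$ with $f(c_1)\in U_1$. Then each pull-back of $\Delta(w,s)$ by $f^m$ which lies in $U_0$ is contained in $D_c(C_0b)$.
\end{lemma}

\begin{proof}
Let $G:U_m\to U_1$ be the inverse of $f^{m-1}$, and let $v=f(c_1)$ be any critical value in $U_1$. Put $\zeta=\chi(w)$ and $\zeta_1=\chi(f^m(c_1))$. The function $g=\psi_v\circ G\circ\chi^{-1}$ is univalent on $\D(\zeta,2s)$ and vanishes at $\zeta_1$. The lens
$$Q=\D(\zeta,2s)\cap\D(\zeta_1,s/2)$$
is connected and contains $\zeta_1$. So $G(\chi^{-1}(Q))$ lies in the pull-back appearing in the hypothesis, and $|g|<b$ on $Q$.

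Let $\xi$ be the point of the segment $[\zeta_1,\zeta]$ at distance $\min(s/4,|\zeta-\zeta_1|)$ from $\zeta_1$. Then $\D(\xi,s/4)\subset Q$ and $|\xi-\zeta|\le7s/4$. Cauchy's estimate gives $|g'(\xi)|\le4b/s$. By the Koebe distortion theorem, $|g'|\le15^4\cdot4b/s$ on the closure of $\D(\zeta,7s/4)$. With $C_0=1+14\cdot15^4$, it follows that $|g|<C_0b$ on the connected open set $T=Q\cup\D(\zeta,7s/4)$. Therefore $X=G(\chi^{-1}(T))$ is a connected open set satisfying
$$\{v\}\cup G(\Delta(w,s))\subset X\subset U_1\cap B_v(C_0b).$$

The disks $B_v(t_*)$ are pairwise disjoint, and the set $G(\Delta(w,s))$ does not depend on $v$. Hence $v=f(c)$ is the only critical value in $U_1$. Thus $f:U_0\setminus f^{-1}(v)\to U_1\setminus\{v\}$ is a connected finite covering of a punctured disk, and $c$ is the only preimage of $v$ in $U_0$. Each component of $f^{-1}(X)\cap U_0$ is mapped onto $X$, and so contains $c$. Consequently $f^{-1}(X)\cap U_0$ is connected and is contained in $D_c(C_0b)$. It contains the pull-backs in question.
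\end{proof}

\subsection{Pull-backs along critical orbits}
For $L\ge1$, we say that $f$ has \emph{property $P(L)$} if there is $t_1\in(0,t_*]$ such that for all $t\le t_1$ and all returns $(c,n)$ to $D_{c'}(t)$,
$$\Pb_{c,n}(D_{c'}(t))\subset B_{f(c)}(t/L).$$
In that case, for $t\le t_1$ and each pull-back $U$ of $D_{c'}(t)$ by $f^n$ with $n\ge1$,
\begin{equation}\label{eq:P}
c\in U\cap\Crit(f)\quad\Longrightarrow\quad U\subset D_c(t/L).
\end{equation}
The following proposition is the main step of the paper.

\begin{proposition}\label{prop:main}
Let $A=4\ell\,3^\ell$ and $K_*=4\ell\,27^\ell C_0$. If $K\ge K_*$ and $K(f,c)>K$ for all $c\in\Crit'(f)$, then $f$ has property $P(K/A)$.
\end{proposition}

\begin{proof}
Choose $t_0\le t_*$ so that $\lambda(c,n)\ge K$ for all returns to the sets $D_{c'}(t_0)$. For $w\in D_{c'}(t_0)$, define $\Delta(w,s)$ by means of $\chi=\phi_{c'}$, and put
$$\omega(w,s)=s\,(|\phi_{c'}(w)|+s)^{\ell'-1}.$$
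Call $(w,s)$ \emph{admissible} if $s>0$ and $|\phi_{c'}(w)|+4s\le t_0^{1/\ell'}$. Then $\omega(w,s)\le t_0$. Observe that if $t\le9^{-\ell}t_0$, $x\in D_{c'}(t)$ and $s'=2t^{1/\ell'}$, then
\begin{equation}\label{eq:center}
(x,s')\text{ is admissible},\qquad D_{c'}(t)\subset\Delta(x,s'),\qquad\omega(x,s')\le3^\ell t .
\end{equation}
So the proposition, with $t_1=9^{-\ell}t_0$, follows from the next statement.

\medskip
\noindent{\bf Claim.} \emph{If $(c,n)$ is a return to $D_{c'}(t_0)$, $w=f^n(c)$ and $(w,s)$ is admissible, then}
$$\Pb_{c,n}(\Delta(w,s))\subset B_{f(c)}\big(4\ell\,\omega(w,s)/K\big).$$

We use induction on $n$, for all $c$, $c'$ and $s$ at once. Write $\zeta=\phi_{c'}(w)$ and $\omega=\omega(w,s)$. Let $U_0,\dots,U_n=\Delta(w,2s)$ be the chain with $f^j(c)\in U_j$.

\emph{Case 1: none of $U_1,\dots,U_{n-1}$ contains a critical point.} This includes the case $n=1$. The function $g$ in \eqref{eq:lambda} is univalent on $\D(\zeta,2s)$, with $g(\zeta)=0$ and $|g'(\zeta)|\le\ell|\zeta|^{\ell'-1}/K$. The Koebe growth theorem gives $|g|<4s|g'(\zeta)|\le4\ell\omega/K$ on $\D(\zeta,s)$, as required.

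\emph{Case 2: there is a largest $j\in\{1,\dots,n-1\}$ such that $U_j$ contains a critical point $c''$.} Put $m=n-j$, so that both $j$ and $m$ are positive and less than $n$. If $c_1\in\Crit'(f)$ and $f(c_1)\in U_{j+1}$, then $w_1=f^m(c_1)$ belongs to $\Delta(w,2s)$. Hence $(w_1,s/2)$ is admissible and $\omega(w_1,s/2)\le3^\ell\omega$. By the induction hypothesis for $(c_1,m)$, the chain $U_j,\dots,U_n$ satisfies the assumption of Lemma~\ref{lem:lens} with $b=4\ell\,3^\ell\omega/K$. Since $K\ge K_*$,
$$t:=C_0b\le9^{-\ell}\omega\le9^{-\ell}t_0 .$$
The lemma shows that the pull-back of $\Delta(w,s)$ by $f^m$ containing $f^j(c)$ lies in $D_{c''}(t)$. Now apply \eqref{eq:center} at $c''$ with $x=f^j(c)$, and the induction hypothesis for $(c,j)$. We get
$$\Pb_{c,n}(\Delta(w,s))\subset\Pb_{c,j}(D_{c''}(t))\subset B_{f(c)}(4\ell\,3^\ell t/K)\subset B_{f(c)}(4\ell\omega/K).$$
This completes the induction.
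\end{proof}

To obtain sharp constants we need to know that a return with moderate derivative comes with a large Koebe space. As in \cite[\S3]{LS}, the tool is the Schwarz lemma.

\begin{lemma}\label{lem:dich}
Assume $P(L)$ and let $M\ge2$. Let $(c,n)$ be a sufficiently deep return, with $f^n(c)$ close to $c'$. Put $\zeta=\phi_{c'}(f^n(c))$ and $t=(M|\zeta|)^{\ell'}$. Then $\zeta\ne0$, and one of the following holds:
\begin{enumerate}
\item[(a)] $f^{n-1}:\Pb_{c,n}(D_{c'}(t))\to D_{c'}(t)$ is conformal, and $\lambda(c,n)\ge LM^{1-\ell}$;
\item[(b)] there is a return $(c,j)$ to some $D_{c''}(t/L)$ with $1\le j<n$ and
$$\lambda(c,n)\ge LM^{1-\ell}\lambda(c,j).$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $f^n(c)=c'$, then $\Pb_{c,n}(D_{c'}(\tau))$ contains a disk about $f(c)$ of radius $\mathrm{const}\cdot\tau^{1/\ell'}$ for all small $\tau$, contrary to $P(L)$. So $\zeta\ne0$.

Let $U_0,\dots,U_n=D_{c'}(t)$ be the chain with $f^i(c)\in U_i$. Let $j\in\{0,\dots,n-1\}$ be maximal such that $U_j$ contains a critical point $c''$, and take $c''=c$ if $j=0$. By $P(L)$, the function
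$$h=\psi_{f(c'')}\circ(f^{n-j-1}|_{U_{j+1}})^{-1}\circ\phi_{c'}^{-1}$$
maps $\D(M|\zeta|)$ into $\D(t/L)$. Cauchy's estimate on $\D(\zeta,(M-1)|\zeta|)$ gives
$$\frac{\ell'|\zeta|^{\ell'-1}}{|h'(\zeta)|}\ge\frac{\ell'(M-1)L}{M^{\ell'}}\ge LM^{1-\ell}.$$
If $j=0$, the left side is $\lambda(c,n)$, and (a) holds. If $j\ge1$, then $f^j(c)\in D_{c''}(t/L)$ by \eqref{eq:P}. By the chain rule, $\lambda(c,n)$ is the product of $\lambda(c,j)$ and the left side, and (b) holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
We first choose a large constant $M_0=M_0(\ell)\ge10$, and then a large constant $C=C(\ell)\ge K_*$. Put $K=r+Cr^{(\ell-2)/(\ell-1)}$, so that $K\ge\max(r,C)$. By hypothesis, all sufficiently deep returns near $c'$ satisfy
\begin{equation}\label{eq:hyp}
\lambda(c,n)>\kappa(\ell')K .
\end{equation}
By Proposition~\ref{prop:main}, $f$ has property $P(K/A)$.

Suppose that $f\notin BC(r)$. Then for arbitrarily small $\delta$ there are $c'\in\Crit'(f)$, $v\in CV(f)$ and a pull-back $W$ of $\tB(c',r\delta)$ by some $f^k$ such that
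\begin{equation}\label{eq:bad}
\dist(W,v)\le\delta\le\diam(W).
\end{equation}
Fix such a $\delta$, small in terms of $f$, $r$ and the constants, and choose $c',v,W$ with $k\ge0$ minimal. By \S\ref{ss:prep}, $v=f(c)$ for some $c\in\Crit'(f)$. Put $R=(r\delta)^{1/\ell'}$.

\medskip
\noindent\emph{Step 1: a definite Koebe space.} This reduction is modeled on the passage between backward contraction and univalent pull-backs in \cite[\S6]{R}. Consider the chain $U_0,\dots,U_k=D_{c'}(M_0^{\ell'}r\delta)$ with $U_0\supset W$. Take $C\ge2AM_0^\ell$. If some $U_j$ with $j<k$ contained a critical point $c''$, then \eqref{eq:P} would give
$$U_j\subset D_{c''}(AM_0^\ell r\delta/K)\subset D_{c''}(r\delta/2)\subset\tB(c'',r\delta).$$
The pull-back of $\tB(c'',r\delta)$ by $f^j$ containing $W$ would then satisfy \eqref{eq:bad}, contrary to the minimality of $k$. Hence
$$g=\psi_v\circ(f^k|_{U_0})^{-1}\circ\phi_{c'}^{-1}$$
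is a well defined univalent function on $\D(M_0R)$.

\medskip
\noindent\emph{Step 2: a return with small derivative.} Suppose that $g$ extends univalently to $\D(MR)$, where $M\ge M_0$ is independent of $\delta$, and put $\gamma=|g'(0)|$. Since $\delta$ is small, $\psi_v(W)\subset g(\D((1+1/M)R))$. Moreover, by \eqref{eq:bad}, $\psi_v(W)$ has Euclidean diameter at least $(1-1/M)\delta$ and lies at distance at most $(1+1/M)\delta$ from $0$. By \eqref{eq:koebe},
$$\delta\le(2+O(1/M))\gamma R,\qquad|g(0)|\le(3+O(1/M))\gamma R .$$
As $M_0$ is large, Rouch\'e's theorem shows that $g$ has a zero $\zeta$ in $\D(4R)$, and \eqref{eq:koebe} gives $|\zeta|\le(3+O(1/M))R$. Thus $(c,k+1)$ is a return with $\phi_{c'}(f^{k+1}(c))=\zeta$. Using \eqref{eq:lambda} and $R^{\ell'}=r\delta$, we obtain
\begin{equation}\label{eq:small}
\begin{aligned}
\lambda(c,k+1)&\le(1+O(1/M))\,2\ell'r\,(|\zeta|/R)^{\ell'-1}\\
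&\le(1+O(1/M))\,\kappa(\ell')\,r .
\end{aligned}
\end{equation}
We take $M_0$ so large that both factors $1+O(1/M)$ in \eqref{eq:small} are at most $2$.

\medskip
\noindent\emph{Step 3: a large Koebe space.} Apply Step 2 with $M=M_0$. The first inequality in \eqref{eq:small}, together with \eqref{eq:hyp} and $K\ge r$, gives $|\zeta|\ge R$. The second gives $\lambda(c,k+1)\le2\kappa(\ell)K$. Put
$$M_1=\Big(\frac{K}{2A\kappa(\ell)}\Big)^{1/(\ell-1)},$$
which is at least $M_0$ if $C$ is large. Apply Lemma~\ref{lem:dich} to $(c,k+1)$ with $L=K/A$ and $M=M_1$. Alternative (b) and \eqref{eq:hyp} would give
$$\lambda(c,k+1)\ge2\kappa(\ell)\lambda(c,j)>2\kappa(\ell)K,$$
which is false. So (a) holds, and $g$ extends univalently to $\D(M_1|\zeta|)\supset\D(M_1R)$.

Now apply Step 2 with $M=M_1$. By \eqref{eq:hyp}, \eqref{eq:small} and $K\ge r$,
$$K<r+O(r/M_1)\le r+C_1r^{\frac{\ell-2}{\ell-1}},$$
where $C_1$ depends on $\ell$ but not on $C$. For $C\ge C_1$ this contradicts the definition of $K$. Hence $f\in BC(r)$.

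The last assertion of the theorem follows because $LD(K_0r)$ implies $\Lambda(f)\ge(C+2)r$. \qed

\section{Backward contraction implies large derivatives}\label{sec:bc2ld}

We keep the notation of \S\ref{sec:ld2bc}.

\begin{lemma}\label{lem:bcP}
If $f\in BC(r)$ with $r\ge4$, then $f$ has property $P(r/4)$. If $r\ge2^{\ell+2}$, then in addition $\lambda(c,n)\ge2^{-\ell-1}r$ for all sufficiently deep returns.
\end{lemma}

\begin{proof}
Let $t$ be small and $\delta=2t/r$. Then $D_{c'}(t)\subset\tB(c',r\delta)$. For a return $(c,n)$ to $D_{c'}(t)$, the set $\Pb_{c,n}(\tB(c',r\delta))$ contains $f(c)$, so its diameter is less than $\delta$. It is therefore contained in $B_{f(c)}(2\delta)=B_{f(c)}(4t/r)$.

For the second statement use induction on $n$ and Lemma~\ref{lem:dich}, with $L=r/4\ge2^\ell$ and $M=2$. Alternative (a) is the desired bound. In alternative (b) we have $t/L\le|\zeta|^{\ell'}$, so the return $(c,j)$ is at least as deep as $(c,n)$. The induction hypothesis applies to it, and $\lambda(c,n)\ge\lambda(c,j)$.
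\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By enlarging $C$, we may assume that $r$ is large in terms of $\ell$. Put
$$M=\Big(\frac{r}{2^{\ell+3}\kappa(\ell)}\Big)^{1/(\ell-1)} .$$
It suffices to prove that $\lambda(c,n)\ge(1-O(1/M))\kappa(\ell')r$ for all sufficiently deep returns near $c'$. We may suppose that $\lambda(c,n)<\kappa(\ell')r$.

Apply Lemma~\ref{lem:dich} with $L=r/4$. By Lemma~\ref{lem:bcP}, alternative (b) would give $\lambda(c,n)\ge\kappa(\ell)r$. So (a) holds, and the function $g$ in \eqref{eq:lambda} is univalent on $\D(M|\zeta|)$. Put $v=f(c)$, $H=\psi_v^{-1}\circ g$ and $\gamma=|g'(\zeta)|$. Then $H(\zeta)=v$, and by $P(L)$ the image of $H$ is close to $v$. By \eqref{eq:koebe}, there is $\theta\in(0,1/3)$, equal to a constant multiple of $1/M$, such that
$$1-\theta\le\frac{\dist(H(\zeta_1),H(\zeta_2))}{\gamma|\zeta_1-\zeta_2|}\le1+\theta$$
for distinct $\zeta_1,\zeta_2\in\D(2|\zeta|)$. Define
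$$R=\tfrac13(1+3\theta)|\zeta|,\qquad\delta=2(1-\theta)\gamma R,\qquad W=H(\D(R)).$$
Then $W$ is a pull-back of $D_{c'}(R^{\ell'})$, and
$$\dist(W,v)\le(1+\theta)\gamma(|\zeta|-R)\le\delta\le\diam(W).$$
Since $\lambda(c,n)\ge1$, \eqref{eq:lambda} gives $\delta\le2\ell|\zeta|^{\ell'}$, so $\delta$ is small. By $BC(r)$, the set $D_{c'}(R^{\ell'})$ cannot be contained in $\tB(c',r\delta)$. For a sufficiently deep return this forces $r\delta\le(1+\theta)R^{\ell'}$. Therefore
$$\lambda(c,n)=\frac{\ell'|\zeta|^{\ell'-1}}{\gamma}\ge\frac{1-\theta}{1+\theta}\,2\ell'r\Big(\frac{|\zeta|}{R}\Big)^{\ell'-1}=\frac{(1-\theta)\,\kappa(\ell')\,r}{(1+\theta)(1+3\theta)^{\ell'-1}},$$
which is the required estimate.
\end{proof}

\section{Backward contraction implies shrinking}\label{sec:shrink}

In this section we prove Theorem~\ref{thm:C} with $r_*=4C_0$, where $C_0$ is given by Lemma~\ref{lem:lens}. Let $f\in BC(r_*)$, and let $x\in J(f)$ be a point which is not parabolic periodic. Choose the orbit $E$ in \S\ref{ss:prep} so that $x\notin E$. By Lemma~\ref{lem:bcP}, $f$ has property $P(C_0)$; let $t_1$ be the corresponding constant.

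The first lemma is a form of the classical shrinking lemma; compare \cite{M}.

\begin{lemma}\label{lem:normal}
Let $h_k:\D\to\CC$ be holomorphic maps with $h_k(0)\in J(f)$, and let $n_k\ge0$ be such that $\Omega_k=f^{n_k}(h_k(\D))$ is disjoint from $E$. If $n_k\to\infty$ or $\diam(\Omega_k)\to0$, then $\diam(h_k(\D(\tau)))\to0$ for each $\tau<1$.
\end{lemma}

\begin{proof}
The maps $h_k$ omit $E$, so they form a normal family. If the conclusion fails, a subsequence converges to a non-constant map $h$. Along it, $h_k(\D)$ eventually contains a fixed neighborhood $N$ of $h(0)\in J(f)$. Since $f^n(N)\supset J(f)\supset E$ for all large $n$, the integers $n_k$ are bounded along this subsequence. But then $\diam(\Omega_k)\ge\diam(f^{n_k}(N))$ is bounded away from zero, a contradiction.
\end{proof}

\begin{lemma}\label{lem:critsmall}
For each $\eps>0$ there is $t>0$ such that all pull-backs of the sets $D_c(t)$, $c\in\Crit'(f)$, have diameter less than $\eps$.
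\end{lemma}

\begin{proof}
By Lemma~\ref{lem:normal}, we can choose $t\le t_1/2$ so that the conclusion holds for each pull-back of $D_c(t)$ by $f^n$ lying in a set which $f^n$ maps conformally onto $D_c(2t)$. For a general pull-back $W$ by $f^n$, use induction on $n$. Consider the chain $U_0,\dots,U_n=D_c(2t)$ with $U_0\supset W$. If $f^n:U_0\to U_n$ is not conformal, some $U_j$ with $j<n$ contains a critical point $c''$. By \eqref{eq:P}, $U_j\subset D_{c''}(t)$. So $W$ lies in a pull-back of $D_{c''}(t)$ by $f^j$, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{lem:stable}
For each $\eps>0$, the point $x$ has a neighborhood all of whose pull-backs have diameter less than $\eps$.
\end{lemma}

\begin{proof}
Choose $b\le t_1/C_0$ so that Lemma~\ref{lem:critsmall} holds with $t=C_0b$. Let $\rho>0$ be small, so that in particular $\D(x,\rho)$ is free. We use Lemma~\ref{lem:lens} with $\chi$ the identity of this disk.

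We claim that if $c\in\Crit'(f)$, $n\ge1$, $w=f^n(c)$ and $|w-x|+4s\le\rho$, then
$$\Pb_{c,n}(\D(w,s))\subset B_{f(c)}(b).$$
Use induction on $n$, and let $U_0,\dots,U_n=\D(w,2s)$ be the chain with $f^j(c)\in U_j$. If $U_1,\dots,U_{n-1}$ contain no critical point, the claim follows from Lemma~\ref{lem:normal}, provided that $\rho$ was chosen small enough, independently of $c$, $n$ and $s$. Otherwise let $j\in\{1,\dots,n-1\}$ be maximal such that $U_j$ contains a critical point $c''$. Each $w_1\in\D(w,2s)$ satisfies $|w_1-x|+4(s/2)\le\rho$. So the induction hypothesis for the time $n-j$ allows us to apply Lemma~\ref{lem:lens} to $U_j,\dots,U_n$. Together with $P(C_0)$ this gives
$$\Pb_{c,n}(\D(w,s))\subset\Pb_{c,j}(D_{c''}(C_0b))\subset B_{f(c)}(b),$$
and the claim is proved.

Now put $s=\rho/4$. Let $W$ be a pull-back of $\D(x,s)$ by $f^n$, and let $U_0,\dots,U_n=\D(x,2s)$ be the chain with $U_0\supset W$. If $f^n:U_0\to U_n$ is conformal, then $\diam(W)<\eps$ by Lemma~\ref{lem:normal}, again because $\rho$ is small. Otherwise, let $j<n$ be maximal such that $U_j$ contains a critical point $c''$. The claim and Lemma~\ref{lem:lens} show that $f^j(W)\subset D_{c''}(C_0b)$. Then $\diam(W)<\eps$ by the choice of $b$.
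\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(1) By Lemma~\ref{lem:stable}, there is a free disk $\D(x,\rho)$ whose pull-backs are so small that each contains at most one critical value, and each one containing a critical point $c$ lies in $D_c(t_1)$. In particular, all these pull-backs are topological disks. We show that $\Omega=\D(x,\rho/2)$ has the required property.

Given $\eps>0$, take $t$ from Lemma~\ref{lem:critsmall}, and an integer $p\ge0$ with $C_0^{-p}t_1\le t$. Let $W$ be a pull-back of $\Omega$ by $f^n$, and let $U_0,\dots,U_n=\D(x,\rho)$ be the chain with $U_0\supset W$. Suppose that more than $p$ of the sets $U_0,\dots,U_{n-1}$ contain a critical point. Repeated use of \eqref{eq:P} shows that one of them lies in some $D_c(C_0^{-p}t_1)$, and so $\diam(W)<\eps$.

In the remaining case, $f^n:U_0\to U_n$ has degree at most $N=(\deg f)^p$. Let $h:\D\to U_0$ be a Riemann map with $h(0)\in W\cap f^{-n}(x)$. Then $(f^n\circ h-x)/\rho$ is a Blaschke product of degree at most $N$. The set where its modulus is less than $1/2$ is covered by at most $N$ disks of pseudo-hyperbolic radius $2^{-1/N}$. Since $h^{-1}(W)$ is a connected subset of this set containing $0$, we have $W\subset h(\D(\tau))$ for some $\tau=\tau(N)<1$. By Lemma~\ref{lem:normal}, $\diam(W)<\eps$ once $n$ is large, uniformly in $W$.

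(2) Let $X$ be such a compact set. By (1), Lemma~\ref{lem:stable} and compactness, there is $\rho>0$ such that all pull-backs of the balls $B(y,\rho)$, $y\in X$, have diameter less than $\dist(X,\Crit(f))$, and such that the diameters of the pull-backs by $f^n$ tend to zero uniformly as $n\to\infty$. For $z\in X$, the pull-back of $B(f^n(z),\rho)$ along the orbit of $z$ is therefore conformal. By the Schwarz lemma, $|Df^n(z)|\to\infty$ uniformly on $X$, which implies uniform expansion.

(3) A Cremer cycle would contradict (2). Suppose that $f$ has a Siegel disk or Herman ring $H$. Its boundary is uncountable, so it contains a point $x$ which is not periodic. Take a connected neighborhood $\Omega$ of $x$ as in (1), and a point $y\in\Omega\cap H$. Then $y$ has a backward orbit $(y_n)$ contained in a compact subset of the Fatou set. The pull-back of $\Omega$ by $f^n$ containing $y_n$ also meets $J(f)$, so its diameter is bounded away from zero. This contradicts (1).
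\end{proof}

\appendix
\section{Sharpness of the constant}\label{sec:sharp}

In this appendix we use the Euclidean metric.

\begin{proposition}\label{prop:ex}
For all $\ell\ge2$ and $K>0$ there is a polynomial $f$ such that $0\in\Crit'(f)$, $\ell_0=\ell_{\max}(f)=\ell$, and
$$K\le K(f,0)<\infty,\qquad K(f,0)\le K(f,c)\quad\text{for all }c\in\Crit'(f).$$
\end{proposition}

\begin{proof}
Consider the family $f_a(z)=1+az^\ell(z^\ell-1)$, $a\ne0$. Its finite critical points are $0$, of order $\ell$, and the solutions of $z^\ell=1/2$, which are simple and have the common image $v_a=1-a/4$. The point $f_a(0)=1$ is fixed, with multiplier $\mu_a=\ell a$. Put $\beta=e^{2\pi i/\ell}$, so that $f_a(\beta)=1$. Each $p_m(a)=f_a^m(v_a)$ is a non-constant polynomial in $a$ with $p_m(0)=1$.

Choose $a_0$ with $p_1(a_0)=\beta$. Then $v_{a_0}$ is not a critical point, and $v_{a_0}^\ell\ne1$. The map $f_{a_0}$ is postcritically finite, so its fixed point $1$ is repelling. Fix an open disk $\cA\ni a_0$ on which $v_a^\ell\ne1$ and $1<\mu_-\le|\mu_a|\le\mu_+$. Fix pairwise disjoint closed disks $V_c$ centered at the finite critical points and avoiding $v_{a_0}$, $\beta$ and $1$. Put $K'=3K\mu_+$, $\Theta_0=K$, and $\Theta_c=K'$ for $c\ne0$.

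Let $Y$ be the set of $a\in\cA$ such that $p_m(a)=1$ for some $m$ and
\begin{equation}\label{eq:Y}
n\ge0,\quad f_a^n(v_a)\in V_c\quad\Longrightarrow\quad|Df_a^{n+1}(v_a)|>\Theta_c .
\end{equation}
Then $a_0\in Y$. For $\eta>0$, let $Z_\eta$ be the open set of $a\in\cA$ for which there is $n\ge0$ with $|f_a^n(v_a)|<\eta$ and $|Df_a^{n+1}(v_a)|<K'$.

\medskip
\noindent{\bf Claim.} \emph{The set $Y\cap Z_\eta$ is dense in $Y$.}

\medskip
Assume the claim. By Baire's theorem, the closure of $Y$ in $\cA$ contains a parameter $a$ which belongs to every $Z_\eta$. For this parameter, \eqref{eq:Y} holds with non-strict inequalities on the interiors of the disks $V_c$. The orbit of $v_a$ accumulates at $0\in J(f_a)$, so all finite critical points lie in $J(f_a)$. Moreover $K\le K(f_a,0)\le K'\le K(f_a,c)$ for $c\ne0$, as required.

To prove the claim, fix $a_1\in Y$ and $m$ with $p_m(a_1)=1$. The forward orbits of $1$ and $v_{a_1}$ form a finite set $S$, which by \eqref{eq:Y} contains no critical point. Each point other than $1$ and $v_{a_1}$ has $2\ell$ distinct non-critical preimages. Hence $\beta$ has an infinite backward orbit consisting of distinct non-critical points. So there are $q\notin S$ and $i\ge1$ with $f_{a_1}^i(q)=1$ and $Df_{a_1}^i(q)\ne0$.

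Let $\Pi_a$ be the Poincar\'e function at $1$, that is, the entire function with
$$\Pi_a(0)=1,\qquad\Pi_a'(0)=1,\qquad\Pi_a(\mu_au)=f_a(\Pi_a(u)).$$
It depends holomorphically on $a$. The function $\Pi_{a_1}$ is onto $\C$, and its critical values lie in $S$. Choose $u_0$ and $u_1$ with $\Pi_{a_1}(u_0)=0$ and $\Pi_{a_1}(u_1)=q$. Both are non-zero and are not critical points of $\Pi_{a_1}$.

On a small disk about $a_1$, continue $u_1$ to a holomorphic function with $f_a^i(\Pi_a(u_1(a)))=1$. For large $k$, choose holomorphic functions $w_k(a)$ near $0$ and $\xi_k(a)$ near $u_0$ on the same disk, such that
$$f_a(w_k(a))=\Pi_a(\mu_a^{-k}u_1(a)),\qquad\Pi_a(\xi_k(a))=w_k(a).$$
Then $|w_k(a)|^\ell=(1+o(1))\,|u_1(a)/a|\,|\mu_a|^{-k}$, uniformly as $k\to\infty$. Let $\Phi(a)=\Pi_a^{-1}(p_m(a))$, defined with the local inverse sending $1$ to $0$. This function has an isolated zero at $a_1$. By Rouch\'e's theorem, for large $N$ and $k$ the equation
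$$\Phi(a)=\mu_a^{-N}\xi_k(a)$$
has a solution $a$, which tends to $a_1$ as $N,k\to\infty$. For this parameter,
\begin{align*}
f_a^{m+j}(v_a)&=\Pi_a(\mu_a^{j-N}\xi_k(a)),&&0\le j\le N,\\
f_a^{m+N+1+j}(v_a)&=\Pi_a(\mu_a^{j-k}u_1(a)),&&0\le j\le k .
\end{align*}
So the orbit of $v_a$ is at $w_k(a)$ at time $m+N$, and at $1$ at time $T=m+N+1+k+i$. By the chain rule and the functional equation,
\begin{gather*}
|Df_a^{m+N}(v_a)|\asymp|\mu_a|^N,\qquad|Df_a^T(v_a)|\asymp|Df_a^{m+N+1}(v_a)|\,|\mu_a|^k,\\
|Df_a^{m+N+1}(v_a)|=(C_2+o(1))\,|\mu_a|^{N-k(\ell-1)/\ell},
\end{gather*}
where $C_2>0$ and the implied constants are independent of $N$ and $k$. Choose $k=k(N)$ so that
$$2K\le C_2|\mu_{a_1}|^{N-k(\ell-1)/\ell}\le2K\mu_+ .$$
The exponent is then bounded and $k\to\infty$ with $N$. For large $N$ we obtain $K<|Df_a^{m+N+1}(v_a)|<K'$ and $|w_k(a)|<\eta$. Thus $a\in Z_\eta$, and \eqref{eq:Y} holds for $n=m+N$.

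For $n<m$, \eqref{eq:Y} holds by continuity. Since $\Pi_a(u)$ is close to $1$ for small $u$, any other visit to a disk $V_c$ takes place a bounded number of steps before time $m+N$ or before time $T$. Both $|Df_a^{m+N}(v_a)|$ and $|Df_a^T(v_a)|$ tend to infinity with $N$, and $|Df_a|$ is uniformly bounded along the orbit. So \eqref{eq:Y} holds at these visits when $N$ is large. Hence $a\in Y\cap Z_\eta$, and the claim is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The condition $LD(\kappa'r)$ implies $\Lambda(f)\ge\kappa'r/\kappa(\ell)$, so the first statement follows from Theorem~\ref{thm:A}. For the second, let $\kappa'<\kappa''<\kappa(\ell)$. Take $f$ from Proposition~\ref{prop:ex} with $K$ large, and put $r=K(f,0)/\kappa''$. Then $f\in LD(\kappa'r)$, while $\Lambda(f)\le\kappa''r/\kappa(\ell)$. Since $r$ is large, Theorem~\ref{thm:B} shows that $f\notin BC(r)$.
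\end{proof}

\end{document}
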